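# A central limit theorem for the giant cluster on arbitrary graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider independent bond percolation on any graph with $n$ vertices and any edge probabilities. We prove that if the second largest cluster has at most $\ell$ vertices with high probability, then the size of the largest cluster is Gaussian up to an additive error of order $\ell\log n$. Thus non-Gaussian fluctuations, such as those on random recursive trees, require a second cluster almost as large as the fluctuations themselves. We deduce a central limit theorem in the whole supercritical phase for bounded-degree vertex-transitive graphs that are not essentially one-dimensional. The method also proves a three-point conjecture of Gladkov and Zimin, with the optimal rate.

## 1. Introduction

Let $G$ be a simple graph with $n\ge2$ vertices. Each edge $e$ is open independently with probability $p_e\in[0,1]$. Write $K_v$ for the open cluster of $v$, and $L_1\ge L_2$ for the two largest cluster sizes, with $L_2=0$ if there is only one cluster.

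### Previous results

Asymptotic normality of $L_1$ has been proved one model at a time. It is due to Stepanov [St] for the complete graph, to Pittel and Wormald [PW] for its barely supercritical phase, to Penrose [P] for boxes in $\mathbb Z^d$, and to Barbour and Röllin [BR] for the configuration model.

Normality can fail. On a random recursive tree with $p=1-c/\log n$, the giant has 1-stable fluctuations of order $n/\log n$ (Schweinsberg [S], Bertoin [B]). This was extended to other trees by Berzunza [Bz] and by Berzunza, Cai and Holmgren [BCH]. Bertoin [B, §2.3(b)] attributes the anomaly to the next largest clusters, which also have size of order $n/\log n$.

Is that the only way normality can fail? To my knowledge, no limit theorem was known for arbitrary graphs. The general result available was Hutchcroft's theorem [H2] that $L_1$ has the order of its median. For supercritical bounded-degree transitive graphs, Easo and Hutchcroft [EH1] proved $L_2=O_P(n/\sqrt{\log n})$; for the law of large numbers for $L_1$, see [E].

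### New results

For $\ell\ge1$ define
$$W=\sum_{\text{clusters }K}\min\{|K|,\,2(|K|-\ell)_+\}.$$
This ignores clusters of size at most $\ell$ and counts those of size at least $2\ell$ in full. We have
$$W\ge L_1-\ell\ \text{ always},\qquad W\le L_1\ \text{ if }L_2\le\ell.\tag{1}$$
Let $d_1$ be the $L^1$-Wasserstein distance between laws. Let $\mathcal N_X$ be the normal law with the mean and variance of $X$.

**Theorem 1.** *There is an absolute constant $C$ such that for every graph, all edge probabilities and every $\ell\ge1$,*
$$\operatorname{Var}W\le24\,n\ell\qquad\text{and}\qquad d_1(W,\mathcal N_W)\le C\ell\log n.$$
*Consequently,*
$$d_1(L_1,\mathcal N_{L_1})\le C\Big(\ell\log n+n\sqrt{\mathbb P(L_2>\ell)}\Big).\tag{2}$$

There is no assumption on degrees, symmetry, expansion or distance from criticality. For a sequence of models, call $L_1$ *asymptotically normal* if $(L_1-a_n)/b_n\Rightarrow\mathcal N(0,1)$ for some $a_n$ and $b_n>0$.

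**Theorem 2.** *Take any sequence of graphs with edge probabilities, with $n\to\infty$. Let $c,C$ denote positive constants.*

1. *If $(L_1-a_n)/b_n$ converges in law and $L_2=o_P(b_n/\log n)$, then the limit is Gaussian or constant.*
2. *If $L_2=o_P(n)$, then $L_1-\mathbb EL_1=o_P(n)$.*
3. *Suppose each vertex is isolated with probability at least $c$, and $\mathbb EL_1\ge cn$. If $L_2=o_P(\sqrt n/\log n)$, then $L_1$ is asymptotically normal.*
4. *Let $\varepsilon=\varepsilon_n\to0$. Suppose $\sum_ep_e\le Cn$, $\mathbb EL_1\ge c\varepsilon n$, and $\mathbb P(|K_v|\ge k)\le C(\varepsilon+k^{-1/2})$ for all $v,k$. If $L_2+\varepsilon^{-2}=o_P(\sqrt{n/\varepsilon}/\log n)$, then $L_1$ is asymptotically normal.*

Part 1 answers the question above up to a factor $\log n$. Parts 3 and 4 turn bounds on the second cluster into central limit theorems. Here are two examples.

- Part 3 applies to the $d$-dimensional hypercube at $p=\lambda/d$ with $\lambda>1$, where $L_1\asymp n$ and $L_2=O_P(\log n)$ [BKŁ].
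- Part 4 applies to the two-dimensional Hamming graph with expected degree $1+\varepsilon$, whenever $\varepsilon\to0$ and $\varepsilon^3n\ge\log^3n$. There $L_1\sim2\varepsilon n$ and $L_2\le2^8\varepsilon^{-2}\log(\varepsilon^3n)$ with high probability [HLS], and the tail bound is the usual branching process bound. This comes within a logarithmic factor of the critical window.

For transitive graphs we also prove the required bound on $L_2$.

**Theorem 3.** *Fix $d$, $\alpha>0$ and $0<p_0<p<1$. Consider connected vertex-transitive graphs of degree at most $d$, with $n\to\infty$ and $\mathbb P_{p_0}(L_1\ge\alpha n)\ge\alpha$. Assume:*

*(I) For some integer $m=m(n)\le n^{1/3}$, every edge cut with at least $m$ vertices on each side has $\omega(\log n)$ edges.*

*Then at parameter $p$ we have $\mathbb P(L_2\ge m)=n^{-\omega(1)}$ and*
$$d_1\Big(\frac{L_1-\mathbb EL_1}{\sqrt{\operatorname{Var}L_1}},\,\mathcal N(0,1)\Big)=O\Big(\frac{m\log n}{\sqrt n}\Big).$$

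Condition (I) excludes only essentially one-dimensional graphs. The results of [DM] or [TT] imply that a set $A$ of at most $n/2$ vertices in such a graph has at least $c(d)\min\{|A|^{1/3},\,n/\operatorname{diam}G\}$ boundary edges. So (I) holds with $m=\lceil\log^4n\rceil$ whenever $\operatorname{diam}G=o(n/\log n)$, which is the condition of Alon, Benjamini and Stacey [ABS].

The last theorem is a pointwise form of the same principle. Write $uv|o$ for the event that $u$ and $v$ lie in one cluster and $o$ in another, and similarly for other partitions.

**Theorem 4.** *In any finite graph, let $u,v,o$ be distinct vertices and $g=\mathbb P(uv|o)$. Then*
$$\mathbb P(u\leftrightarrow o,\ v\leftrightarrow o)-\mathbb P(u\leftrightarrow o)\,\mathbb P(v\leftrightarrow o)\le16\,g\log(1/g).$$
*The order $g\log(1/g)$ is optimal as $g\to0$.*

This proves Conjecture 6.3 of Gladkov and Zimin [GZ], which amounts to saying that the left side is small whenever $g$ is small. Gladkov [G] proved the case where $\mathbb P(uo|v)$ is also small.

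### Sharpness

Take a star with edge probabilities $1/2$, and extend one leaf by an always-open path of length $\lfloor\sqrt n\rfloor$. Then $L_2=O(\sqrt n)$, and the limit of $L_1$ at scale $\sqrt n$ is a Gaussian plus an independent Bernoulli variable. So $o_P(b_n/\log n)$ cannot be replaced by $O_P(b_n)$ in Theorem 2(1). I do not know whether the logarithm can be removed.

A star with $n/\ell$ such arms of length $\ell$ shows that the variance bound has the right order. Site percolation on a star shows that Theorem 1 is special to bond percolation.

### Method

The main new step is Lemma 5: exploring a cluster either reveals very little about $W$, or shows that the cluster is almost certainly large. Martingales along cluster explorations go back to Aizenman, Kesten and Newman [AKN]; see also [H1]. Feeding a covariance formula into Stein's method follows Chatterjee [C]. Section 5 adapts to finite graphs the supercritical sharpness argument of Diskin, Easo, Radhakrishnan, Sudakov and Tassion [DERST].

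## 2. Exploring one cluster

For a function $X$ of the configuration, let $\nabla_eX$ be its value with $e$ open minus its value with $e$ closed.

The *exploration from $u$* reveals edges one at a time. Let $S_t$ be the set of vertices joined to $u$ by the open edges among the first $t$ revealed. The next edge $e_t$ is the first unrevealed edge, in a fixed order, with exactly one endpoint in $S_t$. The exploration ends at the first time $T$ when no such edge exists. Then $S_T=K_u$.

Let $(\mathcal F_t)$ be the filtration of the exploration. Put
$$X_t=\mathbb E[X\mid\mathcal F_t],\qquad\delta_tX=\mathbb E[\nabla_{e_t}X\mid\mathcal F_t],\qquad w_t=p_{e_t}(1-p_{e_t}).$$
Given $\mathcal F_t$, the configuration still has a product law. Let $\mathbb P^0$ and $\mathbb P^1$ be this law with $e_t$ forced closed and forced open, respectively. Then $\delta_tX=\mathbb E^1X-\mathbb E^0X$, and
$$X_{t+1}-X_t=(\mathbf 1_{\{e_t\text{ open}\}}-p_{e_t})\,\delta_tX.$$
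If $A$ is a function of $K_u$ and $B$ is arbitrary, orthogonality of martingale increments gives, for any stopping time $\tau\le T$,
$$\operatorname{Cov}(A,B\mid\mathcal F_\tau)=\mathbb E\Big[\sum_{\tau\le t<T}w_t\,\delta_tA\,\delta_tB\;\Big|\;\mathcal F_\tau\Big].\tag{3}$$

Call $X$ **tame** if, for every edge $e=xy$ and every configuration with $e$ closed,
$$|\nabla_eX|\le\min\{|K_x|/\ell,\ |K_y|/\ell,\ 1\}\,\mathbf 1_{\{K_x\ne K_y\}}.$$
Any 1-Lipschitz function of a tame function is tame.

**Lemma 5.** *Let $X$ be tame and $Y=\exp(-|K_u|/\ell)$. Along the exploration from $u$, the process $\sqrt{Y_t}\,\exp(X_t/12)$ is a supermartingale.*

*Proof.* Fix a step. Let $x$ be the endpoint of $e_t$ outside $S_t$, and write $p=p_{e_t}$ and $q=1-p$. Define $\theta\in[0,1)$ by $\mathbb E^1Y=(1-\theta)\mathbb E^0Y$. Opening $e_t$ merges $K_x$ with $K_u$, so
$$\theta\,\mathbb E^0Y=\mathbb E^0\big[Y\,(1-e^{-|K_x|/\ell});\ u\notin K_x\big].$$
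Given $K_x=K$ with $u\notin K$, the cluster of $u$ is distributed as its cluster in $G-K$. Deleting vertices only shrinks this cluster, so the conditional mean of $Y$ is at least $\mathbb E^0Y$. Since $1-e^{-z}\ge\frac12\min(z,1)$ for $z\ge0$,
$$\theta\ge\mathbb E^0\big[1-e^{-|K_x|/\ell};\ u\notin K_x\big]\ge\tfrac12|\delta_tX|.$$

Put $\eta=1-\sqrt{1-\theta}\ge\theta/2$ and $b=\delta_tX/12$, so that $|b|\le\eta/3$. The supermartingale inequality reads
$$qe^{-pb}+p(1-\eta)e^{qb}\le\sqrt{q+p(1-\eta)^2}.$$
Using $e^z\le1+z+z^2$ for $|z|\le1$, the left side is at most
$$1-p\eta+pq(\eta|b|+b^2)\le1-p\eta+\tfrac49pq\eta^2.$$
The right side equals $\sqrt{(1-p\eta)^2+pq\eta^2}$ and is at most 1. It is therefore at least $1-p\eta+\frac12pq\eta^2$. ∎

Applying the lemma to $X$ and $-X$, we get for every stopping time $\tau\le T$
$$\mathbb E\big[\sqrt{Y_\tau}\,e^{\pm(X_\tau-X_0)/12}\big]\le1.\tag{4}$$

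From now on let $\Lambda=60\log n$. Let $\tau$ be the first time that $|X_t-X_0|>\Lambda$, or $T$ if there is no such time. Say that the exploration *aborts* if $|X_\tau-X_0|>\Lambda$. The increments of $X_t$ have size at most 1, so always $|X_\tau-X_0|\le\Lambda+1$.

We have $\mathbf 1_{\{|K_u|\le2\ell\}}\le e\sqrt Y$ and $\mathbb E[\sqrt Y\mid\mathcal F_\tau]\le\sqrt{Y_\tau}$. Hence (4) gives
$$\mathbb P(\text{abort},\ |K_u|\le2\ell)\le2e\cdot e^{-\Lambda/12}\le6n^{-5}.\tag{5}$$

Define the truncated cluster $\hat K_x$ to be $K_x$ if $|K_x|\le2\ell$, and the symbol $*$ otherwise.

**Lemma 6.** *Let $X$ be tame with $\max X-\min X\le n$. Let $U$ be a $[0,1]$-valued function of $(\hat K_x,\hat K_y)$. Under any product measure,*
$$|\operatorname{Cov}(U,X)|\le(2\Lambda+2)\,\mathbb EU+Cn^{-4}.$$

*Proof.* Explore from $x$ until time $\tau$. If the exploration aborts, guess that $\hat K_x=*$. Otherwise $K_x$ is known, and we guess the true value. By (5), the guess is wrong with probability at most $6n^{-5}$.

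The conditional law is again a product measure, so we can repeat the procedure from $y$ under that law. Let $\mathcal G$ be the information from both explorations. Then
$$|\mathbb E[X\mid\mathcal G]-\mathbb EX|\le2\Lambda+2.$$
The two guesses give a $\mathcal G$-measurable $U'\in[0,1]$ with $\mathbb P(U'\ne U)\le12n^{-5}$. Therefore
$$|\mathbb E[U(X-\mathbb EX)]|\le(2\Lambda+2)\,\mathbb EU'+12n^{-4}.$$
Finally, $\mathbb EU'\le\mathbb EU+12n^{-5}$. ∎

## 3. Proof of Theorem 1

Write
$$W=\sum_u\phi_u,\qquad\phi_u=\min\{1,\,2(1-\ell/|K_u|)_+\},\qquad F=\frac W{2\ell}.$$
Each $\phi_u$ is increasing, and $0\le1-\phi_u\le\mathbf 1_{\{|K_u|\le2\ell\}}$.

A cluster of size $k$ contributes $k-\ell f(k/\ell)$ to $W$, where $f(z)=\min(z,2-z)_+$. If $e=xy$ is closed and joins distinct clusters of sizes $a\ell$ and $b\ell$, then
$$\nabla_eF=\tfrac12\big(f(a)+f(b)-f(a+b)\big).\tag{6}$$
The function $f$ is 1-Lipschitz, takes values in $[0,1]$ and has $f(0)=0$. So $F$ is tame. Since $f$ vanishes on $[2,\infty)$, formula (6) also shows that $\nabla_eF$ is a function of $(\hat K_x,\hat K_y)$ when $e$ is closed.

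**The variance.** Explore from $u$. We have $1-\phi_u\le e\sqrt{Y_T}$ and $z\le12e^{z/12-1}$ for all real $z$. By (4),
$$\operatorname{Cov}(\phi_u,F)=\mathbb E[(1-\phi_u)(F_0-F_T)]\le12.$$
Summing over $u$ gives $\operatorname{Var}W\le24n\ell$.

**Approximate integration by parts.** Let $s^2=\operatorname{Var}F$. We claim that if $H$ is differentiable and $H'$ is 1-Lipschitz, then
$$\big|\operatorname{Cov}(F,H(F))-s^2\,\mathbb EH'(F)\big|\le(3\Lambda+4)s^2+C.\tag{7}$$

Put $X=H'(F)$. This function is tame and has oscillation at most $n$. Fix $u$ and a step $t$ of the exploration from $u$. Let $U=\nabla_{e_t}F\in[0,1]$, so that $\mathbb E^0U=\delta_tF$. Taylor's formula gives
$$\big|\delta_tH(F)-\mathbb E^0[UX]\big|\le\tfrac12\mathbb E^0U^2\le\tfrac12\delta_tF.$$
Lemma 6, applied under $\mathbb P^0$, gives
$$\big|\mathbb E^0[UX]-\delta_tF\cdot\mathbb E^0X\big|\le(2\Lambda+2)\,\delta_tF+Cn^{-4}.$$
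Also $|\mathbb E^0X-X_t|\le1$. Together these yield
$$\big|\delta_tH(F)-X_0\,\delta_tF\big|\le\big(2\Lambda+4+|X_t-X_0|\big)\,\delta_tF+Cn^{-4}.$$

Multiply by $w_t\,\delta_t\phi_u\in[0,1]$, sum over the fewer than $n^2$ steps, and take expectations. We bound $|X_t-X_0|$ by $\Lambda$ for $t<\tau$ and by $n$ afterwards. All the terms $w_t\,\delta_t\phi_u\,\delta_tF$ are nonnegative, so (3) gives
$$\begin{aligned}\big|\operatorname{Cov}(\phi_u,H(F))-X_0\operatorname{Cov}(\phi_u,F)\big|\le{}&(3\Lambda+4)\operatorname{Cov}(\phi_u,F)+Cn^{-2}\\&+n\,\mathbb E\big[\operatorname{Cov}(\phi_u,F\mid\mathcal F_\tau);\ \text{abort}\big].\end{aligned}$$
Since $0\le F\le n$, the conditional covariance is at most $n\,\mathbb P(|K_u|\le2\ell\mid\mathcal F_\tau)$. By (5), the last term is at most $6n^{-3}$. Summing over $u$ and dividing by $2\ell$ proves (7).

**Stein's method.** If $s<1$, then $d_1(F,\mathcal N_F)\le2$. Otherwise put $Z=(F-\mathbb EF)/s$. Stein's bound [CGS, Lemma 2.4] states that
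$$d_1(Z,\mathcal N(0,1))\le\sup_h\big|\mathbb E[Zh(Z)-h'(Z)]\big|,$$
where $h$ ranges over functions with 2-Lipschitz derivative. Apply (7) to $H(z)=\frac12s^2h\big((z-\mathbb EF)/s\big)$. This gives
$$\tfrac12s^3\,\big|\mathbb E[Zh(Z)-h'(Z)]\big|\le(3\Lambda+4)s^2+C.$$
Hence $d_1(F,\mathcal N_F)=s\,d_1(Z,\mathcal N(0,1))\le C\log n$. Multiplying by $2\ell$ gives the bound for $W$.

Finally, (1) implies
$$\|L_1-W\|_2\le\ell+n\sqrt{\mathbb P(L_2>\ell)}.\tag{8}$$
The left side bounds $d_1(L_1,W)$, the difference of the means, and the difference of the standard deviations. This proves (2). ∎

## 4. Proof of Theorem 2

If $L_2=o_P(r_n)$, there is a deterministic $\ell=o(r_n)$ with $\mathbb P(L_2>\ell)\to0$. We choose $\ell$ in this way in each part, with $\ell\ge1$ in parts 2–4. Put $\sigma^2=\operatorname{Var}W$. By (1) and Theorem 1,
$$\frac{\sigma}{\ell\log n}\to\infty\qquad\text{implies}\qquad\frac{L_1-\mathbb EW}{\sigma}\Rightarrow\mathcal N(0,1).\tag{9}$$

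**Part 1.** We may pass to subsequences. If $\ell<1$ along one, then $L_1=n$ with high probability and the limit is constant. So assume $\ell\ge1$. If $\sigma/b_n\to0$ along a subsequence, the limit is constant by (1) and Chebyshev's inequality. Otherwise (9) applies, and convergence of types shows that a nonconstant limit is Gaussian.

**Part 2.** Here $\ell=o(n)$. Combine $\sigma^2\le24n\ell$ with (8).

**Part 3.** The $\phi_u$ are positively correlated by Harris's inequality, and $\mathbb P(\phi_u=0)\ge c$. Hence
$$\sigma^2\ge\sum_u\operatorname{Var}\phi_u\ge c\sum_u(\mathbb E\phi_u)^2\ge c\,(\mathbb EW)^2/n.\tag{10}$$
By (1) this is at least $c'n$, so (9) applies.

**Part 4.** Take $\ell\ge\varepsilon^{-2}$ an integer. We show that $\sigma^2\ge c'n/\varepsilon$, by an argument modelled on O'Donnell and Servedio [OS].

Mark each vertex independently with probability $1-e^{-1/\ell}$. Let $J_v$ be the indicator that $K_v$ contains a mark. The tail assumption gives
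$$M:=\max_v\mathbb EJ_v\le\max_v\frac1\ell\sum_{k=1}^{\ell}\mathbb P(|K_v|\ge k)=O(\varepsilon).$$
Reveal the marks, and then explore all edges touching the clusters of marked vertices. This algorithm determines every $J_v$. The event $R_e$ that it reveals $e$ does not depend on the state of $e$, and $\mathbb P(R_e)\le2M$.

Write $w_e=p_e(1-p_e)$ and $I=\sum_ew_e\,\mathbb E\nabla_eW$. The two-function OSSS inequality [OSSS] gives
$$\operatorname{Cov}(J_u,\phi_u)\le2\sum_e\mathbb P(R_e)\,w_e\,\mathbb E|\nabla_e\phi_u|.$$
Since $\phi_u>0$ forces $|K_u|>\ell$, the left side is at least $(1-e^{-1}-M)\,\mathbb E\phi_u\ge\frac12\mathbb E\phi_u$ for large $n$. Summing over $u$ gives $I\ge\mathbb EW/(8M)$.

Now let $Q=\sum_e(\mathbf 1_{\{e\text{ open}\}}-p_e)\mathbf 1_{R_e}$. This is a martingale sum along the algorithm, so $\mathbb EQ=0$ and
$$\mathbb EQ^2=\sum_ew_e\,\mathbb P(R_e)\le2CnM.$$
If $\nabla_eW>0$, the clusters at the ends of $e$ contain more than $\ell$ vertices in total. In that case $R_e$ has probability at least $1/2$ given the configuration. Thus
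$$\operatorname{Cov}(W,Q)=\sum_ew_e\,\mathbb E[\mathbf 1_{R_e}\nabla_eW]\ge I/2.$$
By Cauchy–Schwarz, $\sigma^2\ge c'(\mathbb EW)^2/(nM^3)$.

The hypotheses imply $\varepsilon^3n\to\infty$ and $\ell=o(\varepsilon n)$, so $\mathbb EW\ge c\varepsilon n/2$. Hence $\sigma^2\ge c''n/\varepsilon$, and (9) applies. ∎

## 5. Proof of Theorem 3

We use three published results.

- **Two-point bound** [EH1, Theorem 2.1]. Under our hypotheses there is $\tau_0=\tau_0(\alpha)>0$ with $\mathbb P_{p_0}(u\leftrightarrow v)\ge\tau_0$ for all $u,v$, once $n\ge2\alpha^{-3}$.
- **Two-ghost inequality** [H1]. On a unimodular (for instance, finite) transitive graph of degree $d$, the $\mathbb P_q$-probability that the ends of a given edge lie in distinct finite clusters, each with at least $k$ vertices, is at most $Cd(qk)^{-1/2}$.
- **Talagrand's inequality** [T]. For $q$ in a compact subset of $(0,1)$ and any function $\psi$,
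$$\operatorname{Var}_q\psi\le C\sum_e\frac{\|\nabla_e\psi\|_2^2}{1+\log(\|\nabla_e\psi\|_2/\|\nabla_e\psi\|_1)}.$$

Fix $p_0<p_1<p_2<p_3<p_4<p$ and couple all parameters monotonically. The cluster of a set means the union of the clusters of its vertices. We also need two elementary facts, both used in [DERST].

**Thinning.** Let $B,R$ be disjoint vertex sets and $0<\kappa\le1$. Replace $1-p_e$ by $(1-p_e)^\kappa$ on some boundary edges of $R$. Then the new value of $\mathbb P(B\not\leftrightarrow R)$ is at most the $\kappa$-th power of the old one. To see this, condition on the cluster of $B$ in $G-R$ and apply Jensen's inequality.

**Sprinkling.** Let $q<q'$. The probability that the $q'$-cluster of a set $S$ and the $q$-cluster of a set $T$ are disjoint, with at least $t$ edges of $G$ between them, is at most $\big(\frac{1-q'}{1-q}\big)^t$. To see this, reveal the $q$-cluster of $T$, and then the $q'$-cluster of $S$ in its complement. The edges between the two are known only to be $q$-closed.

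### Step 1: large sets are usually connected

*For every $\delta>0$ there is $m_0$, independent of $n$, such that $\mathbb P_{p_1}(A\leftrightarrow B)\ge1-\delta$ whenever $|A|,|B|\ge m_0$.*

The idea comes from [EH2]. Let $\psi$ be the fraction of pairs in $A\times B$ that are connected, and let $q\in[p_0,p_1]$. Then $\mathbb E_q\psi\ge\tau_0$.

If, with $e$ closed, one end of $e$ has a cluster of size at most $k$, then $\nabla_e\psi\le2k/m_0$. Taking $k=m_0^{2/3}$, the two-ghost inequality gives $\|\nabla_e\psi\|_1\le Cm_0^{-1/3}$.

Each summand in Talagrand's inequality increases with $\|\nabla_e\psi\|_2$, and $\|\nabla_e\psi\|_2^2\le\|\nabla_e\psi\|_1$. So for large $m_0$,
$$\operatorname{Var}_q\psi\le\frac C{\log m_0}\sum_e\mathbb E_q\nabla_e\psi=\frac C{\log m_0}\,\frac d{dq}\mathbb E_q\psi.$$
For some $q\in[p_0,p_1]$ the derivative is at most $1/(p_1-p_0)$. At this $q$, Chebyshev's inequality gives $\mathbb P_q(\psi=0)\le\delta$ if $m_0$ is large. Monotonicity finishes the step.

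### Step 2: disconnection is exponentially unlikely

For disjoint nonempty sets $S,T$, let $\Phi(S,T)$ be the least number of edges separating them. Define $\epsilon>0$ by $(1-\epsilon)^2=(1-p_3)/(1-p_2)$. The next claim and its proof are adapted from [DERST].

**Claim.** *There are constants $m_0$ and $c>0$ with the following property. If $|T|\ge m_0$ and $t\le c\,\Phi(S,T)$ is a positive integer, then with $\mathbb P_{p_2}$-probability at least $(1-\epsilon)^t$ there are at least $t$ edges between $S$ and the cluster of $T$ in $G'=G-S$.*

*Proof.* Choose constants in this order.

- Take $\kappa\in(0,1]$ with $(1-p_1)^{1+2\kappa}\ge1-p_2$, and put $\eta=1-(1-p_1)^\kappa$.
- Take $\delta$ with $\delta^{1/2}+\delta^{\kappa/2}\le\epsilon/2$. Take $m_0$ from Step 1 and put $r=m_0$.
- Let $b$ bound the numbers of vertices and edges in a ball of radius $2r$.
- Take $j$ with $(1-\eta^b)^j\le\epsilon/2$, and put $c=1/(4db^2j)$.

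Let $\omega,\xi,\zeta$ be independent percolations on $G'$ with parameters $p_1,\eta,\eta$. Their union is dominated by $p_2$-percolation.

We grow a set $R\supseteq T$, all of whose vertices are connected to $T$ in this union, together with a set $D$. Initially $R=T$ and $D=\emptyset$. At the start of each round, $\omega$ has been revealed only on edges meeting $R$, $\xi$ only on edges inside $R$, and $\zeta$ only on edges inside $D$. We stop once $t$ edges join $R$ to $S$.

Suppose we have not stopped. Let $N$ be the set of neighbours of $S$ in $G'-R$. For a ball $B$ of $G'$, consider the two increasing events
$$\{B\leftrightarrow R\text{ in }G'\}\qquad\text{and}\qquad\{B\setminus R\leftrightarrow N\text{ in }G'-R\}.$$
Call an event *likely* if its $\mathbb P_{p_1}$-probability is at least $1-\sqrt\delta$.

A ball of $G'$ of radius $r-1$ either contains a neighbour of $S$, or is a ball of $G$ and so has at least $m_0$ vertices. By Step 1, the union of its two events has probability at least $1-\delta$. By Harris's inequality, one of the two is likely.

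Call a vertex *good* if both events are likely for its ball of radius $r$ in $G'$. Along a path from $N$ to $R$, the second event is certain at the start and the first is certain at the end. So every such path contains a good vertex. By Menger's theorem there are at least $\Phi(S,T)-t$ edge-disjoint such paths. Hence there are at least $(\Phi(S,T)-t)/d$ good vertices.

As long as $|D|\le bjt$, this number exceeds $b(|D|+j)$. We can therefore greedily choose $j$ good vertices whose $r$-balls are disjoint from each other and from $D$. Reveal $\zeta$ inside these balls and add them to $D$. With probability at least $1-\epsilon/2$, one of them, say $B$, is entirely $\zeta$-open.

Next reveal the $\omega$-cluster $A$ of $B\setminus R$ in $G'-R$, and reveal $\xi$ on the edges between $A$ and $R$. None of these variables was revealed before. With probability at least $1-\sqrt\delta$, the set $A$ meets $N$. By thinning, with probability at least $1-\delta^{\kappa/2}$, either $B$ meets $R$ or a $\xi$-open edge joins $A$ to $R$.

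If all this happens, replace $R$ by $R\cup A$. This preserves the conditions on what has been revealed, and adds an edge between $R$ and $S$. Each round succeeds with conditional probability at least $1-\epsilon$. At most $t$ rounds are needed, so $|D|\le bjt$ throughout. ∎

Take $t=\lfloor c\,\Phi(S,T)\rfloor$. Condition on the $p_3$-cluster $S'$ of $S$, and suppose it avoids $T$. Then $\Phi(S',T)\ge\Phi(S,T)$, and the edges of $G-S'$ are unconditioned. The claim for $S'$, together with sprinkling, gives
$$\mathbb P_{p_3}(S\not\leftrightarrow T)\,(1-\epsilon)^t\le(1-\epsilon)^{2t}.$$
Condition (I) forces $m\to\infty$, since degrees are bounded. So (I) yields $\rho=n^{-\omega(1)}$ such that
$$\mathbb P_{p_3}(S\not\leftrightarrow T)\le\rho\qquad\text{whenever }|S|,|T|\ge m.\tag{11}$$

### Step 3: there is only one big cluster

Call a cluster *big* if it has at least $m$ vertices. Take $m^2$ disjoint sets of size $m$. By (11), with probability at least $1-m^2\rho$ the first set is $p_3$-connected to all the others. Its cluster then has at least $m^2$ vertices, so a big $p_3$-cluster exists.

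Fix $u,v$. Condition on the $p$-cluster $S$ of $v$ and the $p_3$-cluster $T$ of $u$, and suppose they are big and disjoint. In $G-S$, the boundary edges of $T$ are independently $p_4$-open with a fixed positive probability. The edges of $G-S$ not meeting $T$ are unconditioned.

Let $\Psi$ count the edges between $S$ and the $p_4$-cluster of $u$. The conditional mean of $(1-p_3)^\Psi$ is the probability that $S\not\leftrightarrow T$ in the $p_4$-configuration, after the boundary of $S$ is resampled with parameter $p_3$. By (11) and thinning, this is at most $\rho^{\kappa'}$ for a constant $\kappa'>0$. By Markov's inequality there is a deterministic $t=\omega(\log n)$ such that $\Psi\ge t$ with conditional probability at least $1/2$.

Sprinkling now gives
$$\mathbb P(S\text{ and }T\text{ are big and disjoint})\le2\Big(\frac{1-p}{1-p_4}\Big)^t=n^{-\omega(1)}.$$
Take a union bound over $u,v$. With probability $1-n^{-\omega(1)}$, every big $p$-cluster contains every big $p_3$-cluster, and a big $p_3$-cluster exists. On this event $L_2<m$.

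Finally take $\ell=m$. Each vertex is isolated with probability at least $(1-p)^d$, and $\mathbb EL_1\ge\alpha^2n$. So (10) and (8) give $\operatorname{Var}L_1\ge c'n$. Inequality (2) completes the proof. ∎

## 6. Proof of Theorem 4

We track a relative entropy along the exploration, in the spirit of Dewan and Muirhead [DeM].

Explore from $u$. Let $A$, $B$ and $\Gamma$ be the indicators of $u\not\leftrightarrow o$, $v\not\leftrightarrow o$ and $uv|o$. We must bound $\operatorname{Cov}(A,B)$.

Fix a step, with $x$ the endpoint of $e_t$ outside $S_t$. Put $a^i=\mathbb E^iA$ and $g^i=\mathbb E^i\Gamma$ for $i=0,1$. Steps with $w_t=0$ or $a^0=0$ contribute nothing below. For the other steps define
$$\theta=\mathbb P^0(x\leftrightarrow o\mid u\not\leftrightarrow o),$$
$$\beta_1=\mathbb P^0(uv|xo),\qquad\beta_2=\mathbb P^0(uo|xv),\qquad\gamma=\mathbb P^0(u|xv|o).$$
Opening $e_t$ merges $K_u$ and $K_x$. Hence
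$$\delta_tA=-a^0\theta,\qquad\delta_tB=-(\beta_1+\beta_2),\qquad g^1-g^0=\gamma-\beta_1.$$

**Bounding the covariance increment.** Van den Berg, Häggström and Kahn [BHK] proved that, given $u\not\leftrightarrow o$, increasing functions of $K_u$ and of $K_o$ are negatively correlated. This gives $\beta_1\le g^0\theta$.

Next, condition on a value of $K_x$ that contains $v$ but neither $u$ nor $o$. The conditional probability of $u\not\leftrightarrow o$ is at least $a^0$. So $\gamma\ge a^0(\gamma+\beta_2)$. Combining the two bounds,
$$\delta_tA\,\delta_tB\le\theta\big(a^0\beta_1+(1-a^0)\gamma\big)\le g^0\theta^2+\theta\,(g^1-g^0)_+.$$

Put $r=\sqrt{g^1}-\sqrt{g^0}$ and $r'=\sqrt{g^1}-\sqrt{g^0(1-\theta)}$. Then $\theta\sqrt{g^0}\le2(r'-r)$. If $r\le0$, the last bound is at most $4(r'-r)^2$. If $r>0$, it is at most $(\theta\sqrt{g^0}+r)^2\le(2r'-r)^2$. In both cases
$$\delta_tA\,\delta_tB\le8(r^2+r'^2).\tag{12}$$

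**An entropy potential.** The relative entropy $D(\pi\|\rho)$ of two Bernoulli laws is at least $-2\log z\ge1-z^2$, where $z=\sqrt{\pi\rho}+\sqrt{(1-\pi)(1-\rho)}$. That is,
$$D(\pi\|\rho)\ge\big(\sqrt{\pi(1-\rho)}-\sqrt{\rho(1-\pi)}\big)^2.$$
Let $h\ge\Gamma$ be a random variable and $h^i=\mathbb E^ih$. If $\Gamma_t>0$, the expected decrease of $\Gamma_t\log(h_t/\Gamma_t)$ in this step is
$$\Gamma_t\,D\Big(\frac{p_{e_t}g^1}{\Gamma_t}\,\Big\|\,\frac{p_{e_t}h^1}{h_t}\Big)\ge\frac{w_t}{h_t}\Big(\sqrt{g^1h^0}-\sqrt{g^0h^1}\Big)^2.$$
For $h=1$ the right side is $w_tr^2$. For $h=A$ it is at least $w_tr'^2$, because $A_t\le a^0$. If $\Gamma_t=0$, then $r=r'=0$.

Now consider the potential
$$\Gamma_t\log(1/\Gamma_t)+\Gamma_t\log(A_t/\Gamma_t),$$
read as 0 when $\Gamma_t=0$. It starts at no more than $2g\log(1/g)$ and equals 0 at time $T$. Each step lowers it by at least $w_t(r^2+r'^2)$ in conditional mean. By (3) and (12), $\operatorname{Cov}(A,B)\le16\,g\log(1/g)$.

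**Optimality.** Take a path $u=x_0,\dots,x_m=v$ and join each $x_i$ to $o$. Give all $k=2m+1$ edges probability $1/2$, so that $g=2^{-k}$.

List the edges as $x_0o,\,x_0x_1,\,x_1o,\dots,x_mo$. Mark an edge to $o$ if it is open, and a path edge if it is closed. Then $u\leftrightarrow o$ exactly when the first mark is in an odd position. Likewise $v\leftrightarrow o$ exactly when the last mark is in an odd position.

The events "first mark at $i$" and "last mark at $j$" have covariance $0$ if $i<j$, covariance $2^{-k-1}$ if $i=j$, and covariance $-2^{-k-1-(i-j)}$ if $i>j$. Summing over odd $i$ and $j$ gives
$$\operatorname{Cov}(A,B)\ge\tfrac13(m+1)\,g\ge\tfrac15\,g\log(1/g).\qquad∎$$
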